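\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\tV}{\widetilde V}
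\newcommand{\tM}{\widetilde M}
\newcommand{\tY}{\widetilde Y}

\begin{document}

\title[Tensor categories of Harish-Chandra modules]{Tensor categories of Harish-Chandra modules of vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a strongly finitely generated vertex operator algebra of CFT type on which a connected reductive group $K$ acts through currents. Assume that the $K$-invariant functions on the associated variety of $V$ are finite over those pulled back by the moment map. We prove that all weak $V$-modules that are integrable for $\fk[t]$ form a vertex tensor category. If $V$ is simple and self-contragredient, then those of finite length form a ribbon category.

Weight modules of $\widehat{\mathfrak{sl}}_2$ at admissible level are a special case, and there are applications in every Lie type. The $N=2$ dual used by Creutzig for $\mathfrak{sl}_2$ is replaced by a coset of $V$ times many free fermions. The main technical result is a $C_1$-cofiniteness theorem for this coset, proved by letting the number of fermions tend to infinity.
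\end{abstract}

\maketitle

\section{Introduction}

Weight modules and Harish-Chandra modules of a simple Lie algebra are both defined by local finiteness for a reductive subalgebra. We ask when the affine analogue of such a category has an associative fusion product. Our criterion applies to general vertex operator algebras.

Let $V$ be a strongly finitely generated vertex operator algebra of CFT type. Put $R_V=V/C_2(V)$ and let $X_V$ be its variety of characters. Let $K$ be a connected reductive group of automorphisms of $V$, not necessarily acting faithfully. We assume that its Lie algebra acts by the zero modes of an equivariant map $\fk\to V_1$. Every $V$-module is then a $\widehat\fk$-module, and there is a moment map $\mu:X_V\to\fk^*$.

\begin{definition}
A weak $V$-module is a \emph{Harish-Chandra module} if $\fk[t]$ acts locally finitely, $\fk$ semisimply and $t\fk[t]$ locally nilpotently. These modules form an abelian category $\HC(V,K)$.

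The pair $(V,K)$ is \emph{multiplicity-free} if $R_V^K$ is a finite module over $S(\fk)^K$. Equivalently, $0\in\overline{Kx}$ for every $x\in X_V$ with $\mu(x)$ nilpotent.
\end{definition}

The basic example is $L_k(\mathfrak{sl}_2)$ at an admissible level, with $K$ a maximal torus. Creutzig \cite{C} proved that its weight modules form a vertex tensor category. Rigidity followed in \cite{CMY3,NORW}, and a quantum supergroup description in \cite{CLe}. Earlier results of this kind concern the $\beta\gamma$-system \cite{AW} and the $\mathcal B_p$-algebras \cite{CMY2}.

For general $V$, Huang \cite{H} constructed the tensor structure on $C_1$-cofinite modules. McRae \cite{Mc2} proved its rigidity when $V$ is simple and self-contragredient and the category is closed under contragredients. Harish-Chandra modules are usually neither $C_1$-cofinite nor lower-bounded, so these theorems do not apply to them.

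\begin{theorem}\label{thm:intro}\textup{(Theorems \ref{thm:main} and \ref{thm:ribbon})}
Let $(V,K)$ be multiplicity-free.
\begin{enumerate}
\item $L_0$ is locally finite on every Harish-Chandra module, and $\HC(V,K)$ is a vertex tensor category.
\item If $V$ is simple and self-contragredient, then the modules of finite length form a tensor subcategory, and it is a ribbon category.
\end{enumerate}
\end{theorem}

There is no condition on the level of $\widehat\fk$, and no classification of modules is used. For $\mathfrak{sl}_2$ we recover the existence and rigidity theorems above. Other affine cases are the following.

\begin{corollary}\label{cor:affine}
Both conclusions hold for $V=L_k(\g)$ in these cases.
\begin{enumerate}
\item $(\g,K)$ is $(\mathfrak{sl}_n,GL_{n-1})$ or $(\mathfrak{so}_n,SO_{n-1})$, and $k$ is admissible.
\item $\fk$ is the fixed point subalgebra of any involution of $\g$, and one of the following holds:
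\begin{itemize}
\item $\g$ has type $A$ and $k$ is admissible with denominator two;
\item $\g$ has type $B$, $C$, $F$ or $G$ and $k$ is admissible with denominator the lacing number;
\item $\g$ has type $D_4$, $E_6$, $E_7$ or $E_8$ and $k=-h^\vee/6-1$.
\end{itemize}
\end{enumerate}
\end{corollary}

The outline of the proof is that of \cite{C}: add free fermions, prove $C_1$-cofiniteness over a Kazama--Suzuki type subalgebra, and return by the theory of extensions. In our generality the coset cannot be identified. We therefore add $N$ copies of a fermion system and let $N$ tend to infinity, while rescaling $V$ so that it becomes commutative. A point of the associated variety of the coset then turns into a curve $e^{t\mu(x)}x$ in $X_V$, and our hypothesis controls such curves.

That cosets become orbifolds at large level is due to Creutzig and Linshaw \cite{CLi}, and Lemma \ref{lem:hilbert} adapts Linshaw's Hilbert theorem \cite{L}. The rigidity argument is that of Etingof and Penneys \cite{EP} in the form of \cite{Mc2}. The hypothesis was suggested by the Gaiotto conjecture \cite{BFT}, which treats the pair $(GL_n,GL_{n-1})$ geometrically.

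We do not prove that the hypothesis is necessary. It usually fails for a maximal torus in higher rank, so Theorem \ref{thm:intro} does not settle the conjecture on weight modules in \cite{C}.

\subsection{Organization}
Section \ref{sec:voa} contains general facts on $C_1$-cofiniteness. The limiting algebra is studied in Section \ref{sec:limit} and the coset for large $N$ in Section \ref{sec:coset}. The key result, Theorem \ref{keythm}, is proved in Section \ref{sec:C1}. Sections \ref{sec:tc} and \ref{sec:ribbon} prove the two parts of Theorem \ref{thm:intro}, and Section \ref{sec:ex} treats the affine examples.

\section{Vertex operator algebra modules}\label{sec:voa}

Vertex superalgebras are $\frac12\ZZ_{\geq0}$-graded with weight zero space $\CC\one$, and the odd part is the part of non-integral weight. The subscript $+$ denotes the part of positive weight. Inequalities between complex numbers refer to real parts. A graded space is \emph{restricted} if its part of weight $\leq h$ is finite-dimensional for each $h$.

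\subsection{$C_1$-cofiniteness}
Let $U$ be a vertex operator superalgebra. We call a $U$-module $X$ \emph{cofinite} if it is a restricted generalized module and $\rk X:=\dim X/C_1(X)$ is finite. A sum of cofinite submodules is \emph{locally cofinite}.

For an intertwining operator $\cY$ defined on $X_1\otimes X_2$, let $X_1X_2$ be the span of its coefficients. Modulo negative modes of $u$ applied to $\cY(x_1,z)x_2$ one has
\begin{equation}\label{eq:ward}
\begin{split}
\cY(u_{(-1)}x_1,z)x_2&\equiv\pm\sum_{i\geq0}z^{-i-1}\cY(x_1,z)u_{(i)}x_2,\\
\cY(x_1,z)u_{(-1)}x_2&\equiv\pm\sum_{i\geq0}(-z)^{-i-1}\cY(u_{(i)}x_1,z)x_2.
\end{split}
\end{equation}
Both formulas lower the total weight of the two arguments. We recall the proof of the next lemma because our targets are not known in advance to be lower-bounded.

\begin{lemma}[\cite{Mi}]\label{lem:miyamoto}
If $X_1$ and $X_2$ are cofinite, then so is $X_1X_2$, and $\rk X_1X_2\leq\rk X_1\rk X_2$.
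\end{lemma}
\begin{proof}
Let $x_i$ and $y_j$ be homogeneous lifts of bases of the two $C_1$-quotients. By \eqref{eq:ward}, $X_1X_2$ is spanned by negative modes applied to the coefficients of the $\cY(x_i,z)y_j$. Its weights in each class modulo $\frac12\ZZ$ are therefore bounded below.

A functional $\varphi$ in the graded dual of its $C_1$-quotient is determined by the functions $\varphi(\cY(x_i,z)y_j)$. By \eqref{eq:ward} and the $L_{-1}$-derivative property, they solve a first order linear system that is independent of $\varphi$. This gives the bound.
\end{proof}

For a graded subspace $E\subset U_+$ and a graded subspace $Y_0$ of a lower-bounded module, let $\langle E\rangle Y_0$ be the span of all products of negative modes of $E$ applied to $Y_0$. Put $\langle E\rangle=\langle E\rangle\one$.

\begin{lemma}\label{lem:closure}
If $E_{(m)}E\subset\langle E\rangle$ for $m\geq0$, then $\langle E\rangle$ is a subalgebra. If also $E_{(m)}Y_0\subset\langle E\rangle Y_0$ for $m\geq0$, then $\langle E\rangle Y_0$ is an $\langle E\rangle$-module.
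\end{lemma}
\begin{proof}
Consider $u_{(m)}y$ for monomials $u,y$ and use induction on $\wt u+\wt y$. If both are generators, use the hypothesis. Otherwise remove the first mode of $y$ by the commutator formula, or that of $u$ by the iterate formula. Each resulting term is a product of smaller total weight, or a negative mode of $E$ applied to one.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $U$ be strongly finitely generated and $A\subset B$ restricted modules. If $A$ and $B/A$ are locally cofinite, then so is $B$.
\end{lemma}
\begin{proof}
Let $E$ be a space of strong generators, of weights $\leq d$. Let $X\subset B/A$ be cofinite with preimage $B'$, and choose $h$ with $X=\langle E\rangle X_{\leq h}$. Choose a cofinite $A'\subset A$ containing $A_{\leq h+d}$. Then $B'/A'\to X$ is bijective in weights $\leq h+d$. So $\langle E\rangle(B'/A')_{\leq h}$ is a submodule by Lemma \ref{lem:closure}. Its preimage in $B$ is cofinite and maps onto $X$.
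\end{proof}

The following uses the filtration of Gaberdiel and Neitzke \cite{GN}.

\begin{proposition}\label{prop:finite}
Let $U'\to U$ be a graded homomorphism of strongly finitely generated vertex operator superalgebras, such that $R_U$ is finite over $R_{U'}$. If a weak $U$-module $Y$ is generated by a cofinite $U'$-submodule $X$, then $Y$ is cofinite.
\end{proposition}
\begin{proof}
We first make $Y$ graded. Let $u_{(m)}$ act on $\bigoplus_{d\in\CC}Yq^d$ as $u_{(m)}q^{\wt u-m-1}$ and embed $X$ by $x\mapsto xq^{\wt x}$. The submodule generated maps onto $Y$, and we replace $Y$ by it.

Choose a finite-dimensional graded complement $X_0$ to $C_1(X)$. Let $G_pY$ be spanned by the vectors $u^1_{(m_1)}\cdots u^r_{(m_r)}x$ with $x\in X_0$, $m_i\in\ZZ$ and $\sum\wt u^i\leq p$. The modes generate a supercommutative algebra $\mathcal O$ of operators on $\gr Y$. An element of $\mathcal O$ that kills $X_0$ is zero. Hence $u\mapsto\sum u_{(m)}z^{-m-1}$ defines a homomorphism $R_U\to\mathcal O((z))$.

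Let $u\in U'$, $m\geq0$ and $x\in X_0$. The vector $u_{(m)}^nx$ is a combination of products of $(-1)$-modes of $U'$ applied to $X_0$. Comparing weights, it lies in $G_{n(\wt u-1)+C}Y$ for a constant $C$. So $u_{(m)}$ is nilpotent in $\mathcal O$.

Modulo any prime ideal of $\mathcal O$, the elements of $R_{U'}$ thus map to power series. By integrality so do those of $R_U$. Therefore the finitely many non-zero modes $u_{(m)}$, $m\geq0$, of the strong generators of $U$ are nilpotent in $\mathcal O$. It follows that $Y$ is spanned by negative modes applied to finitely many homogeneous vectors. Its graded pieces are finite-dimensional and $L_0$-stable, so $L_0$ is locally finite and $Y$ is cofinite.
\end{proof}

\begin{lemma}\label{lem:even}
Let $U=U_1\otimes V_\ZZ$ be strongly finitely generated, where $V_\ZZ$ is a pair of free fermions. A cofinite $U$-module is cofinite over the even part $U^{\bar0}$.
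\end{lemma}
\begin{proof}
The module is $X\otimes V_\ZZ$ with $X$ cofinite over $U_1$. Work modulo its $C_1$-subspace for $U^{\bar0}$. Using the Heisenberg field and $e^{\pm2}$, we see that it is spanned by the $X\otimes e^i$ with $|i|\leq1$.

For odd $b\in U_1$, the $(-1)$-modes of $b\otimes e^{\pm1}$ show that $b_{(-1)}x\otimes e^{\pm1}$ and $b_{(-2)}x\otimes e^0$ vanish. So each of the three pieces is a quotient of $X/C_2(X)$ on which the even part of $(R_{U_1})_+$ acts by zero. Now $X/C_2(X)$ is a finite $R_{U_1}$-module, and that even part generates an ideal of finite codimension.
\end{proof}

\subsection{Affine modules}\label{sec:affine}
Write $\fk=\fs\oplus\fz$ with $\fs$ semisimple and $\fz$ central, and put $\fs_-=t^{-1}\fs[t^{-1}]$. Let $E_\nu$ be the simple module of highest weight $\nu$. A vector in the $E_\nu$-isotypic component has \emph{type} $\nu$. A vector is \emph{singular} if it is killed by $t\fs[t]$.

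Call a level \emph{positive} if $k+h^\vee>0$ on each simple factor of $\fs$. Let $X$ be an $\widehat\fs$-module of positive level that satisfies the Harish-Chandra conditions. The Sugawara zero mode $D$ is locally finite on $X$, with eigenvalues $\geq0$. On the part of type $\nu$ of $X/\fs_-X$ it acts by a Casimir eigenvalue $h_\nu$, which grows quadratically in $\nu|_\fs$.

We call the types in $X/\fs_-X$ the \emph{generating types} of $X$. The lowest eigenvalue of $D$ is the least $h_\nu$ among them. By \eqref{eq:ward},
\begin{equation}\label{eq:types}
\text{the generating types of $X_1X_2$ occur in $(X_1/\fs_-X_1)\otimes(X_2/\fs_-X_2)$.}
\end{equation}

\section{Free fermions and the classical limit}\label{sec:limit}

Let $(V,K)$ be multiplicity-free. We make two further assumptions, which are removed in Section \ref{sec:tc}:
\begin{itemize}
\item $K$ is the product of a simply connected semisimple group and a torus;
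\item the level of $V$ is positive on $\fs$ and non-degenerate on $\fz$.
\end{itemize}
Let $V_\fk\to V$ be the homomorphism from the universal affine vertex operator algebra of this level.

Let $\Sigma$ consist of the fundamental weights, a basis of the characters of the torus, and the negatives of that basis. Fix a finite-dimensional graded $K$-stable space $P\supset V_1$ of strong generators of $V$. Fix a finite-dimensional $K$-module $F$ that contains $\CC$, $P$ and all $E_\nu$ with $\nu\in\Sigma$. Let $\cF$ be the algebra of free fermions $\psi(f),\psi^*(f^*)$ of weight $\frac12$, for $f\in F$ and $f^*\in F^*$. Put $W=\cF^{GL(F)}$.

\begin{lemma}[cf.\ \cite{FKRW,L}]\label{lem:W}
$W$ is strongly finitely generated, and each $GL(F)$-isotypic component of $\cF$ is a cofinite $W$-module.
\end{lemma}
\begin{proof}
Bosonize $\cF$ with Heisenberg fields $x_1,\dots,x_r$, where $r=\dim F$. By Weyl's formula, the highest weight vectors of weights $0$ and $(1,0,\dots,0)$ have characters
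\[
\chi=\prod_{i=1}^r\prod_{n\geq i}(1-q^n)^{-1}\qquad\text{and}\qquad q^{1/2}(1+q+\dots+q^{r-1})\chi.
\]
Filter by the number of Heisenberg modes. The element $w_i=\sum_a(\partial^{i-1}\psi_a)\psi_a^*$ of $W$ has leading term $\frac1i\sum_ax_a^i$, and $\partial^m\psi_1$ has leading term $x_1^m\psi_1$.

So the ordered monomials in negative modes of $w_1,\dots,w_r$, applied to $\one$ and to the $\partial^m\psi_1$ with $m<r$, are linearly independent. By the characters they are bases of the two spaces. The same holds for $\psi^*$. Hence $\cF$ is locally cofinite by Lemma \ref{lem:miyamoto}. Finally, the multiplicity spaces are simple $W$-modules \cite{FKRW}.
\end{proof}

Let $\cA=\gr V$ for Li's standard filtration, in which $\partial^nb$ has degree $\wt b$ for $b\in P$. It is a commutative differential algebra, generated by the image of a homomorphism $R_V\to\cA$ \cite{A1}. We write $\mu(x)\in\cA$ for the class of the current $x\in\fk$.

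Let $Y$ be the module $V$. When $V=V_\fk$ we also allow $Y$ to be the Weyl module of a fundamental weight, graded from zero and with its PBW filtration. Let $Y_0$ be the lowest weight space. Put
\[
\cF^\infty=\bigcup_N\cF^{\otimes N},\qquad \cB=\cA\otimes\cF^\infty,\qquad \cB(Y)=\gr Y\otimes\cF^\infty.
\]
We call the factors of $\cF^\infty$ \emph{flavours}. The \emph{charge} of a monomial is the list of its fermion numbers in all flavours. The currents of flavour $\alpha$ are written $j_\alpha(x)$, for $x\in\mathfrak{gl}(F)$.

The fermions allow us to eliminate high derivatives of generators of $V$. Since $P$ is a summand of $F$, there is an invariant $G\in P\otimes\psi_\alpha^*(F^*)$ whose zero mode $Q$ satisfies $Q\psi_\alpha(b)=b$ for $b\in P$. By Lemma \ref{lem:W} there is $n_0$ such that, for $n\geq n_0$, we have $\partial^n\psi_\alpha(b)=\sum w_{(-1)}\Psi$. Here $w\in W_+$ and $\Psi\in\cF_+$ have flavour $\alpha$. Applying the derivation $Q$ gives
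\begin{equation}\label{eq:susy}
(\partial^nb)\,y=\sum w_{(-1)}\bigl((Q\Psi)y\bigr)+\sum(Qw)_{(-1)}(\Psi y)\qquad(n\geq n_0)
\end{equation}
for every $y\in\cB(Y)$ that does not involve the flavour $\alpha$. Both $w$ and $Qw$ lie in $\cB^K_+$, and $Qw$ has non-zero charge.

\begin{lemma}\label{lem:hilbert}
For each $\nu$ there is $d_0$ such that every vector of $\cB(Y)$ of type $\nu$ and weight $d>d_0$ is a sum of vectors $s_{(-n)}y$, with $n\geq1$, $s\in\cB^K_+$ and $y$ of type $\nu$. If $Y=V$ and $\nu=0$, one can take $\wt s<d$.
\end{lemma}
\begin{proof}
Call the derivatives of fermions and of elements of $P$ letters, and put $E=P\oplus F\oplus F^*$. By Hilbert's finiteness theorem and Weyl's polarization theorem, the multilinear invariants of $E\oplus Y_0\oplus E_\nu^*$ are generated in bounded degree. So there is $\beta$ such that a vector of type $\nu$ with more than $\beta$ letters has the required form, modulo vectors with fewer letters.

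Now consider a monomial of large weight with at most $\beta$ letters. If it contains some $\partial^nb$ with $n\geq n_0$, use \eqref{eq:susy}. Otherwise its factor in some flavour has large weight and lies in one of finitely many $GL(F)$-isotypic components; then use Lemma \ref{lem:W}. In both cases project the result to type $\nu$.
\end{proof}

The next lemma is the only place where multiplicity-freeness is used.

\begin{lemma}\label{lem:character}
Let $\xi:\cB^K\to\CC$ be a linear map with the following properties.
\begin{enumerate}
\item[(a)] $\xi(\one)=1$, $\xi(s_{(-1)}s')=\xi(s)\xi(s')$ and $\xi(\partial s)=0$.
\item[(b)] $\xi$ is invariant under permutations of the flavours. If $s$ has non-zero charge, then $\xi(s)=0$, and also $\xi(s_{(0)}s')=0$ when $s,s'$ are even.
\item[(c)] $\xi(\mu(y)+j_1(y))=0$ for $y\in(\cA\otimes\fs)^K$, where $\mu$ and $j_1$ are extended $\cA$-linearly.
\item[(d)] $\xi$ vanishes on $(\cF^\infty)^K_+$ and on the image of $S(\fk)^K_+$.
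\end{enumerate}
Then $\xi(\cB^K_+)=0$.
\end{lemma}
\begin{proof}
\noindent{\bf Step 1:} $\xi$ defines a polynomial curve in $X_V$.

By \eqref{eq:susy}, (a), (b) and (d), $\xi$ factors through $(\bar\cA\otimes\cF^\infty)^K$, where
\[
\bar\cA=\cA/(\partial^nP:n\geq n_0).
\]
This algebra is finitely generated. Its points are polynomial curves $\gamma(t)$ in $X_V\subset P^*$, and $\partial$ integrates to translation in $t$. On $\bar\cA^K$ the character $\xi$ is evaluation at a unique closed orbit $K\gamma$. The stabilizer $H$ of $\gamma$ is reductive, and hence so is $\fk^H$.

Since $\xi\circ\partial=0$, translations preserve this orbit. They define an algebraic homomorphism from the additive group to $N_K(H)/H$. The Lie algebra of the latter is a quotient of $\fk^H$ by a central toral subalgebra. So there is a nilpotent $a\in\fk^H$ with $\gamma(t)=e^{ta}\gamma(0)$.

\smallskip
\noindent{\bf Step 2:} $\gamma=0$.

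Let $y,y'\in(\cA\otimes\fk)^K$. The first two flavours carry level one currents of $\mathfrak{gl}(F\otimes\CC^2)$. Let $s,s'\in\cB^K$ be the currents $y\otimes e_{12}$ and $y'\otimes e_{21}$, which have coefficients in $\cA$. Then
\[
s_{(0)}s'=j_1(yy')-j_2(y'y)+\tr_F\bigl((\partial y)y'\bigr).
\]
By (b) and (c), the invariants $\tr_F((\partial y)y')$ and $\mu([y,y'])$ agree at $\gamma$.

Let $m\in\fk^H$ correspond to $\mu(\gamma(0))$ under the trace form of $F$. As the orbit is closed, $y(\gamma)$ and $y'(\gamma)$ range over all of $\fk^H$. Also $(\partial y)(\gamma)=[a,y(\gamma)]$. It follows that $a-m$ is orthogonal to $[\fk^H,\fk^H]$. By (d), $m$ is nilpotent. So $a$ and $m$ both lie in $[\fk^H,\fk^H]$, and $a=m$.

By multiplicity-freeness there are $g_i\in K$ with $g_i\gamma(0)\to0$. Then $g_im\to0$ too, and therefore $g_i\gamma\to0$. The orbit is closed, so $\gamma=0$. Thus $\xi(\bar\cA^K_+)=0$.

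\smallskip
\noindent{\bf Step 3:} The remaining invariants.

The algebra of highest weight vectors in $\bar\cA/(\bar\cA_+^K)$ is generated by finitely many homogeneous $f_i$, of $K$-weights $\nu_i$. A non-zero monomial $\prod f_i^{m_i}$ has no non-trivial submonomial of $K$-weight zero. This forces $\sum m_i\leq C(1+|\sum m_i\nu_i|)$. Indeed, otherwise a limit of normalized exponents gives a relation among the $\nu_i$ with non-negative real coefficients. There is then an integral relation with the same support, and eventually it gives a submonomial. So type $\nu$ occurs in this quotient only in weights $O(1+|\nu|)$.

Let $s\in(\bar\cA_+\otimes\cF^{\otimes j})^K$ be homogeneous. In $s_{(-1)}^n\one$ the first tensor factor has weight at least $n$. The second has weight $O(n)$, so its types have norm $O(\sqrt n)$. For large $n$ the vector therefore lies in the ideal generated by $\bar\cA^K_+$, and $\xi(s)^n=0$. Together with (d) this proves the lemma.
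\end{proof}

\section{The Kazama--Suzuki coset for many fermions}\label{sec:coset}

For a module $M$ put $\tM=M\otimes\cF^{\otimes N}$. From now on $\widehat\fk$ acts on $\tM$ by the diagonal currents $J$. Let $S\subset\tV$ be the subalgebra of singular $K$-invariant vectors. It commutes with $\widehat\fs$.

Choose a graded $K$-equivariant splitting $\gr Y\to Y$ and multiply it by $N^{-p}$ in filtration degree $p$. This identifies $\tY$ with a subspace of $\cB(Y)$. Write $a*_ny$ for the products of $\cB(Y)$, and $a_{(n)}y$ for those of $\tY$. Give $\cB(Y)$ the $\ell^1$-norm for a basis formed from a homogeneous basis of $\gr Y$ and the fermion monomials.

All estimates are made in weights below a fixed bound. Their constants may depend on that bound, but not on $N$. A basis vector then involves boundedly many flavours, and there are finitely many basis vectors up to permutation of flavours. Consequently:
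\begin{itemize}
\item the products $*_n$ are $O(1)$, and $a_{(n)}y=a*_ny+O(N^{-1}\|a\|\|y\|)$;
\item the operators $J_m$ for $m\geq0$ and $N^{-1}J_m$ for $m<0$ are $O(1)$;
\item only a fixed finite set of types occurs, and $h_\nu=O(N^{-1})$ for these;
\item in Lemma \ref{lem:hilbert}, a vector $x$ can be decomposed with $\sum\|s\|\|y\|=O(\|x\|)$.
\end{itemize}

\begin{lemma}\label{lem:projector}
In bounded weight and for large $N$, the singular vectors form a complement to $\fs_-\tY$. The projection $\pi$ onto them is $O(1)$, commutes with $K\times GL_N$ and preserves $\widehat\fs$-submodules. Moreover
\begin{equation}\label{eq:approx}
\pi\bigl((\pi a)_{(n)}\pi y\bigr)=\pi(a*_ny)+O(N^{-1}\|a\|\|y\|).
\end{equation}
If $a$ is $K$-invariant, the outer $\pi$ on the left can be omitted.
\end{lemma}
\begin{proof}
Let $D_+$ be $D$ minus its zero mode Casimir term. It is a sum of terms $J_{-m}J_m$, $m>0$, with coefficients $O(N^{-1})$. So it is $O(1)$ and its image lies in $\fs_-\tY$.

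Filter $\fs_-\tY$ by the total degree $i\geq1$ of the negative modes. On the $i$-th quotient $D_+$ is semisimple, with eigenvalues of the form $i+h_\lambda-h_\nu$. For large $N$ these are $>\frac12$. Put
\[
\pi=\prod_{i,\lambda,\nu}\Bigl(1-\frac{D_+}{i+h_\lambda-h_\nu}\Bigr),
\]
a product with boundedly many factors. It kills $\fs_-\tY$ and fixes singular vectors. Since $D_+\pi=0$, the eigenvalues of $D$ on its image are $<1$. So the image consists of singular vectors. Expanding the product gives
\begin{equation}\label{eq:expand}
\pi y=y+N^{-1}\sum J_{-m}y',\qquad m>0,\qquad \sum\|y'\|=O(\|y\|),
\end{equation}
with the $y'$ in the $\widehat\fs$-module generated by $y$.

Insert this expansion for $a$ and $y$. Modulo $\fs_-\tY$, formula \eqref{eq:ward} replaces each $J_{-m}$ by non-negative modes acting on the other argument. These are $O(1)$, which proves \eqref{eq:approx}. If $a$ is $K$-invariant, then $\pi a\in S$ preserves singular vectors.
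\end{proof}

Let $\Sigma'$ be the set of sums of at most $p$ elements of $\Sigma$. Take $p$ so large that $\Sigma'$ contains the types of $E_\nu\otimes E_{\nu'}$ for $\nu,\nu'\in\Sigma$, and the types of $\cB$ up to the top weight of $P$. Fix $d_0\geq2$, at least this top weight, such that Lemma \ref{lem:hilbert} holds for all $\nu\in\Sigma'$, for both $V$ and $V_\fk$, and for all the modules $Y$. Define
\[
S^\circ=\langle (S_+)_{\leq d_0}\rangle,\qquad U=\text{the subalgebra of $\tV$ generated by $S^\circ$ and $J(\fs)$}.
\]
For $\nu\in\Sigma'$, let $X_\nu(Y)\subset\tY$ be the $U$-module generated by the singular vectors of type $\nu$ and weight $\leq d_0$. Put $X_\nu=X_\nu(V)$, so that $X_0=U$. Note that $U$ contains the conformal vector of $\tV$ and, as $\CC\subset F$, a pair of free fermions.

\begin{proposition}\label{prop:generation}
Let $d_1>2d_0$. For large $N$, $S^\circ$ is a subalgebra containing $S_{\leq d_1}$. Each $X_\nu(Y)$ is cofinite and contains all singular vectors of type $\nu$ and weight $\leq d_1$.
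\end{proposition}
\begin{proof}
Let $x$ be singular of type $\nu$ and weight in $(d_0,d_1]$. Decompose it by Lemma \ref{lem:hilbert} and apply $\pi$. By \eqref{eq:approx},
\[
x=\sum(\pi s)_{(-n)}\pi y+O(N^{-1}\|x\|).
\]
The error is again singular of type $\nu$, and for large $N$ its norm is at most $\frac12\|x\|$. Iterating gives an exact decomposition
\begin{equation}\label{eq:decomp}
x=\sum s_{(-n)}y,\qquad \sum\|s\|\|y\|=O(\|x\|),
\end{equation}
with $s\in S_+$ and $y$ singular of type $\nu$. If $x\in S$, then $\wt s<\wt x$. Now use induction on the weight and Lemma \ref{lem:closure}.
\end{proof}

Write $S_\fk^\circ$ and $U_\fk$ for the algebras attached to $V_\fk$. They map to $S^\circ$ and $U$.

\begin{proposition}\label{prop:lisse}
For large $N$, $R_U$ is finite over $R_{U_\fk}$.
\end{proposition}
\begin{proof}
It suffices to treat $S^\circ$ and $S_\fk^\circ$. Suppose that finiteness fails for infinitely many $N$. For these there is a character $\xi_N$ of $R_{S^\circ}$ that vanishes on $(S^\circ_\fk)_+$ but not on $S^\circ_+$.

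The flavour currents $\mathfrak{sl}_N$ lie in $S^\circ$. They act integrably, so their root vectors are nilpotent in $R_{S^\circ}$. The nilradical of the even part of $R_{S^\circ}$ is a Poisson ideal. Hence every character is $SL_N$-invariant. In particular, an even element of non-zero $\mathfrak{sl}_N$-weight is nilpotent, and so are its brackets with even elements. In weights $<N/2$ every monomial omits a flavour. There, non-zero charge implies non-zero $\mathfrak{sl}_N$-weight, and $\xi_N\pi$ is invariant under all permutations of flavours.

Rescale $\xi_N$ by the grading so that $\xi_N\pi$ has norm one on the invariants of weight in $(0,d_0]$. By \eqref{eq:decomp} and induction, $\xi_N\pi$ is defined and $O(1)$ in each fixed weight for large $N$. A subsequence therefore converges pointwise to some $\xi:\cB^K\to\CC$. By permutation invariance the normalization involves only the first $2d_0$ flavours. So $\xi(\cB^K_+)\neq0$.

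We check the hypotheses of Lemma \ref{lem:character}. Properties (a) and (b) follow from \eqref{eq:approx} and the second paragraph. Property (d) holds because $\xi_N$ kills $(S^\circ_\fk)_+$. For (c), let $y=\sum y_i\otimes x_i\in(\cA\otimes\fs)^K$. Then $\pi$ kills
\[
N^{-1}\sum_iJ(x_i)_{-1}y_i=\mu(y)+N^{-1}\sum_{\alpha=1}^Nj_\alpha(y)+O(N^{-1}),
\]
and $\xi_N\pi(j_\alpha(y))$ does not depend on $\alpha$. This gives (c), and the lemma yields a contradiction.
\end{proof}

The next statement is needed only for rigidity. Products are taken in $\tV$.

\begin{proposition}\label{prop:pairs}
For large $N$ the following hold.
\begin{enumerate}
\item If $\nu,\nu'\in\Sigma$, then $X_\nu X_{\nu'}\subset\sum X_\lambda$, summed over the types $\lambda$ of $E_\nu\otimes E_{\nu'}$.
\item If $\nu\in\Sigma$ and $\nu',\nu+\nu'\in\Sigma'$, then $X_{\nu+\nu'}\subset X_\nu X_{\nu'}$.
\end{enumerate}
\end{proposition}
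\begin{proof}
(1) Let $\varphi\neq0$ be a functional on the $C_1$-quotient of $X_\nu X_{\nu'}$, supported in weight $h$. Put $\Phi(x,x')=\sum_n\varphi(x_{(n)}x')$. Let $c$ be the norm of $\Phi$ on pairs of vectors of weight $\leq d_0$. By \eqref{eq:ward}, $c\neq0$. By \eqref{eq:expand}, \eqref{eq:decomp} and \eqref{eq:ward}, the norm of $\Phi$ in total weight $\leq2d_0+1$ is $O(c)$. But
\[
\Phi(\partial x,x')=(h-\wt x-\wt x')\Phi(x,x').
\]
So $h$ is bounded independently of $N$. Take $d_1$ above this bound. By Lemma \ref{lem:projector}, $X_\nu X_{\nu'}$ is generated by singular vectors of weight $\leq d_1$. Their types are restricted by \eqref{eq:types}, and Proposition \ref{prop:generation} applies.

(2) Let $y$ lie in a copy of $E_{\nu+\nu'}$ in $\cB$, and let $\alpha$ be a flavour not involved in it. The product of this copy with $\psi_\alpha^*(E_\nu^*)$ contains $E_{\nu'}$. Contraction with $\psi_\alpha(E_\nu)$ then gives a non-zero map $E_\nu\otimes E_{\nu'}\to E_{\nu+\nu'}$. Hence $y=\sum\psi_\alpha(f_i)*_0y_i$ with $f_i\in E_\nu$ and $y_i$ of type $\nu'$. Apply \eqref{eq:approx} and iterate as in Proposition \ref{prop:generation}.
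\end{proof}

We now fix $N$ so large that these three propositions hold, and that $h_\nu<1$ for all $\nu\in\Sigma'$.

\section{$C_1$-cofiniteness in $\HC(V,K)$}\label{sec:C1}

Let $\mathbb V_\lambda$ be the Weyl module of $E_\lambda$ at the level of $V$. For a simple Lie algebra, McRae \cite{Mc1} proved the following. A homomorphism $E_\lambda\otimes E_{\lambda'}\to E_\nu$ extends to an intertwining operator $\mathbb V_\lambda\otimes\mathbb V_{\lambda'}\to\mathbb V_\nu\{z\}$, provided that $h_{\nu'}-h_\nu\notin\ZZ_{>0}$ for all types $\nu'$ of $E_\lambda\otimes E_{\lambda'}$. At positive level this condition holds for $\nu=\lambda+\lambda'$, on each simple factor of $\fs$.

\begin{theorem}\label{keythm}
For every $M$ in $\HC(V,K)$, the module $\tM$ is locally cofinite over $U$ and over $U^{\bar0}$.
\end{theorem}
\begin{proof}
We first work over $U_\fk$. The algebra $\tV_\fk$ is generated by $U_\fk$ and the fermions. These lie in cofinite submodules by Proposition \ref{prop:generation}. So $\tV_\fk$ is locally cofinite by Lemma \ref{lem:miyamoto}.

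The same two results show that $\widetilde{\mathbb V}_\lambda$ is locally cofinite for fundamental $\lambda$. The surjective intertwining operators just recalled, tensored with the vertex operator of $\cF^{\otimes N}$, extend this to every dominant weight of $\fs$. The Heisenberg subalgebra of $V_\fk$ generated by $\fz$ is a tensor factor of $U_\fk$. We may therefore also let $\fz$ act by an arbitrary character.

A vector of $M$ generates a $\widehat\fk$-module $M_0$ with a finite filtration by quotients of such Weyl modules. By Lemma \ref{lem:extension}, $\tM_0$ is locally cofinite over $U_\fk$. Hence so is $\tM$. Propositions \ref{prop:lisse} and \ref{prop:finite} show that $\tM$ is locally cofinite over $U$. The last assertion is Lemma \ref{lem:even}.
\end{proof}

\section{Existence of vertex tensor category}\label{sec:tc}

By a vertex tensor category we mean the braided monoidal structure of Huang, Lepowsky and Zhang \cite{HLZ}, in the form for direct limits \cite{CMY1} that is also used in \cite{C}. Thus $\boxtimes$ represents logarithmic intertwining operators and is right exact. The associator compares their products and iterates, and the twist is $e^{2\pi iL_0}$.

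\begin{theorem}[\cite{H,MN,CKM}]\label{thm:existence}
Let $A$ be a vertex operator algebra that is locally cofinite over a subalgebra with the same conformal vector. Then the $A$-modules that are locally cofinite over this subalgebra form a vertex tensor category.
\end{theorem}

Here Huang \cite{H} treats the cofinite modules of the subalgebra. McRae and Negron \cite{MN} treat their unions, without assuming that the category is abelian. The passage to $A$ is the theory of extensions of \cite{CKM,CMY1}; see \cite[Section 1.2]{MN}.

\begin{theorem}\label{thm:main}
If $(V,K)$ is multiplicity-free, then every Harish-Chandra module is a generalized $V$-module, and $\HC(V,K)$ is a vertex tensor category.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the even part of the fermion algebra on a $K$-module. It is a lattice vertex operator algebra, so its weak modules are semisimple \cite{DLM}. The functor $M\mapsto M\otimes\Lambda$ identifies $V$-modules with those $V\otimes\Lambda$-modules that are sums of copies of the vacuum module of $\Lambda$. It also identifies intertwining operators, and its image is closed under subquotients and images of intertwining operators. Finally, $M\otimes\Lambda$ is Harish-Chandra for the diagonal currents if and only if $M$ is.

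So we may replace $V$ by $V\otimes\Lambda$, which does not change $X_V$ or $\mu$. We may also replace $K$ by a finite cover. Taking many copies of a faithful $K$-module, we obtain the two assumptions of Section \ref{sec:limit}.

Now let $\Lambda$ be the even part of $\cF^{\otimes N}$. By Theorem \ref{keythm}, $L_0$ is locally finite on Harish-Chandra modules, and Theorem \ref{thm:existence} applies to $U^{\bar0}\subset V\otimes\Lambda$. The resulting category contains $M\otimes\Lambda$ for all $M$ in $\HC(V,K)$.

The tensor product of two such objects has the form $M\otimes\Lambda$. It is locally cofinite, and $U^{\bar0}$ contains the diagonal currents. So $\fk[t]$ is locally finite and $t\fk[t]$ is locally nilpotent on it. The action of $\fz$ is semisimple, because $\fz$-weights add under intertwining operators. Hence $M$ is Harish-Chandra.
\end{proof}

\section{Ribbon categories}\label{sec:ribbon}

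In this section $V$ is also simple and self-contragredient. By the reduction just made we may keep the assumptions of Section \ref{sec:limit}. Again $\Lambda$ is the even part of $\cF^{\otimes N}$.

\subsection{Finiteness of multiplicity spaces}
Every dominant weight is uniquely a sum $\nu=\nu_1+\dots+\nu_m$ of elements of $\Sigma$ with no cancelling pair. Put
\[
X^\nu=X_{\nu_1}\cdots X_{\nu_m},\qquad \tV^n=\sum_{\langle\nu,2\rho^\vee\rangle\leq n}X^\nu.
\]
By Proposition \ref{prop:pairs} we have $X^\nu X^{\nu'}\subset X^{\nu+\nu'}$, and $X_\nu\subset X^\nu$ for $\nu\in\Sigma'$. The union of the $\tV^n$ is thus a subalgebra containing the generators of $\tV$, so it equals $\tV$. Each $\fz$-weight component of $\tV^n$ is cofinite.

The next proof is a chiral version of Kostant's Casimir argument for the quadratic equations of the flag variety.

\begin{proposition}\label{prop:kostant}
There is $\epsilon>0$ such that the eigenvalues of $D$ on $\tV/\tV^{n-1}$ are $\geq\epsilon n^2$ for all $n$.
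\end{proposition}
\begin{proof}
Let $\varphi$ be a homogeneous functional on $\tV^n$ that is supported on type $\lambda$ and kills $\tV^{n-1}+\fs_-\tV^n$. Suppose that $\varphi(X^\nu)\neq0$. It suffices to prove $h_\lambda\geq h_\nu$.

The module $X_{\nu_i}$ is generated over $\widehat\fs$ by singular vectors $E_{\nu_i}\otimes T_i$, with $T_i$ an $S^\circ$-module. For $t=(t_1,\dots,t_m)$, $t_i\in T_i$, consider
\[
\Phi_t(z)(e_1\otimes\dots\otimes e_m)=\varphi\bigl((e_1\otimes t_1)(z_1)\cdots(e_m\otimes t_m)(z_m)\one\bigr).
\]
These are rational functions with values in $(\bigotimes E_{\nu_i})^*$. They are not all zero, by the Ward identities for $\widehat\fs$.

Let $\Omega_{ij}$ act by $h_{\nu'}-h_{\nu_i}-h_{\nu_j}$ on the type $\nu'$ in $E_{\nu_i}\otimes E_{\nu_j}$. Let $\tau_{ij}$ be its value for $\nu'=\nu_i+\nu_j$. Consider the Knizhnik--Zamolodchikov connection
\[
\nabla=d-\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j).
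\]
Then $\nabla_{\partial_i}\Phi_t$ is obtained by applying the coset operator $L_{-1}$ to $t_i$. So the span $\mathcal E$ of the $\Phi_t$ over $\CC(z_1,\dots,z_m)$ is $\nabla$-stable.

We claim that $\Omega_{ij}=\tau_{ij}$ on the leading coefficient at $z_i=z_j$ of any element of $\mathcal E$. Expand the product of the $i$-th and $j$-th fields in $z=z_i-z_j$. By Proposition \ref{prop:pairs}, the terms in $X_{\nu'}$ with $\nu'<\nu_i+\nu_j$ contribute only to $\tV^{n-1}$. So we may regard the expansion as a series in a quotient of $X_{\nu_i+\nu_j}$.

This series is determined by its component in the lowest $D$-eigenspace and its covariance under $\fs[t]$. Indeed, if that component vanishes, then the leading coefficient is singular of a type in $E_{\nu_i}\otimes E_{\nu_j}$. It then has $D<1$, so it is zero. Hence the series factors as
\[
\bigl(p(e_i\otimes e_j)+O(z)\bigr)\otimes\tau(t_i,t_j;z).
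\]
Here $p$ is the projection onto $E_{\nu_i+\nu_j}$, and the first factor is the corresponding intertwining operator of Weyl modules, divided by its leading power of $z$. The Ward identities express correlation functions of descendants through those of singular vectors, with coefficients regular at $z=0$. So $\Phi_t=(p^*+O(z))\Psi_t$ for some series $\Psi_t$, where the operator in brackets does not depend on $t$. Since $p^*$ is injective, the claim follows.

Let $r=\dim\mathcal E$. Span $\bigwedge^r\mathcal E$ by a polynomial vector $\Theta$ with coprime entries. It is homogeneous of some degree $\delta\geq0$. We have $\nabla\Theta=\eta\Theta$ for a dilation invariant form $\eta$, with at most logarithmic poles on the diagonals. By the claim its residues are $-r\tau_{ij}$, so $\eta=-r\sum\tau_{ij}\,d\log(z_i-z_j)$.

On $\mathcal E$ we have $\sum\Omega_{ij}=h_\lambda-\sum h_{\nu_i}$, while $\sum\tau_{ij}=h_\nu-\sum h_{\nu_i}$. Contracting with the Euler field gives $r(h_\lambda-h_\nu)=\delta\geq0$.
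\end{proof}

Let the subscript $d,c$ denote the generalized eigenspace with $D=d$ and $\fz$-weight $c$. Call a Harish-Chandra module $M$ \emph{admissible} if each $(M\otimes\Lambda)_{d,c}$ is restricted. Subquotients of admissible modules are admissible.

\begin{corollary}\label{cor:admissible}
Finitely generated Harish-Chandra modules are admissible, and they are closed under $\boxtimes$.
\end{corollary}
\begin{proof}
Write $\tM=\tV Z$ with $Z$ cofinite, and fix $d,c$. Only finitely many $\fz$-weight components of $\tV$ contribute to $\tM_{d,c}$. Let $A$ be their sum and put $A^n=A\cap\tV^n$. The module $Z$ has finitely many generating types. By Proposition \ref{prop:kostant} and \eqref{eq:types}, $D>d$ on $AZ/A^nZ$ for large $n$. So $\tM_{d,c}$ lies in the cofinite module $A^nZ$.

If $Z_1,Z_2$ generate $\tM_1,\tM_2$, then the Jacobi identity shows that $Z_1Z_2$ generates $(M_1\boxtimes M_2)\otimes\cF^{\otimes N}$. Now apply Lemma \ref{lem:miyamoto}.
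\end{proof}

\subsection{Duals}

\begin{proposition}\label{prop:dual}
There is an exact contravariant involution $M\mapsto M^\vee$ on admissible modules, with natural isomorphisms $\Hom(M'\boxtimes M,V)\cong\Hom(M',M^\vee)$ for all $M'$ in $\HC(V,K)$.
\end{proposition}
\begin{proof}
Let $L$ be the direct sum of the duals of the joint generalized eigenspaces of $D$, $\fz$ and $L_0$ on $M\otimes\Lambda$. These eigenspaces are finite-dimensional.

Fix $d$, $c$ and a cofinite submodule $A\subset V\otimes\Lambda$. Let $X\subset M\otimes\Lambda$ be the $\widehat\fs$-submodule of $\fz$-weight $c$ on which $L_0-D<e$. By admissibility, the lowest eigenvalue of $D$ on $X$ tends to infinity as $e\to-\infty$. By \eqref{eq:types}, $D>d$ on $AX$ for some $e$.

Thus a mode of $A$ can reach the eigenspace $D=d$ from $\fz$-weight $c$ only if it starts where $L_0\geq D+e\geq e$. For fixed $L_0$ this leaves finitely many eigenspaces. So the contragredient vertex operators of \cite{FHL} preserve $L$ and are lower truncated on it. This makes $L$ a Harish-Chandra module of $V\otimes\Lambda$. It pairs non-degenerately with $M\otimes\Lambda$, so it has the form $M^\vee\otimes\Lambda$. Exactness and $M^{\vee\vee}=M$ are clear.

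An invariant pairing of $M'$ with $M$ maps $M'\otimes\Lambda$ to sums of joint generalized eigenvectors, that is, into $L$. So $\Hom(M',M^\vee)$ is the space of invariant pairings. As $V$ is self-contragredient, these correspond to intertwining operators of type $\binom{V}{M'\,M}$, by the usual adjoint and skew-symmetry formulas \cite{FHL,HLZ}. Those formulas apply here because $L_0$ is locally finite and $L_1$ is locally nilpotent by Theorem \ref{keythm}, and $V$ is lower-bounded.
\end{proof}

\begin{lemma}\label{lem:growth}
If $M$ is finitely generated, then $\dim\Hom(M^{\boxtimes j},V)\leq C^j$ for some $C$.
\end{lemma}
\begin{proof}
The constant $C$ may change from line to line. As in Corollary \ref{cor:admissible}, $M^{\boxtimes j}\otimes\cF^{\otimes N}$ is generated by a cofinite module $Z_j$ with $\rk Z_j\leq C^j$. Its generating types, including their $\fz$-weights, have norm $O(j)$.

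If $f:M^{\boxtimes j}\to V$ is non-zero, then $f(Z_j)$ meets some $\tV_{d,c}$ with $d=O(j^2)$ and $c=O(j)$. The invariant form pairs this space non-degenerately with $\tV_{d,-c}$. By Proposition \ref{prop:kostant}, the latter lies in $A_j=\sum_{|\nu|\leq Cj}X^\nu$. So the vacuum component of $f$ is a non-zero functional on $A_jZ_j$, and it kills the $C_1$-subspace. By Lemma \ref{lem:miyamoto}, $\rk A_jZ_j\leq C^j$.
\end{proof}

\subsection{Rigidity}
We do not yet know that finite length is preserved by $\boxtimes$. So we cannot quote the theorem of \cite{Mc2}, and we repeat the argument of \cite{EP,Mc2} inside $\HC(V,K)$.

\begin{proposition}\label{prop:rigid}
Every simple Harish-Chandra module $X$ is rigid, with dual $X^\vee$.
\end{proposition}
\begin{proof}
Put $Y=X^\vee$ and $Z=X\boxtimes Y$. Choose non-zero maps $e:Y\boxtimes X\to V$ and $\tilde e:Z\to V$; both are unique up to a scalar. Let $R$ be the kernel of the map $Z\to Z^\vee$ given by the pairing $b=\tilde e\circ(1\boxtimes e\boxtimes1)$. By Proposition \ref{prop:dual}, $1\boxtimes e$ vanishes on $R\boxtimes X$.

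\smallskip
\noindent{\bf Step 1:} $\tilde e|_R=0$.

Otherwise $\tilde e|_R$ is surjective. For $g\in\operatorname{End}(X^{\boxtimes j})$ define a partial trace $X^{\boxtimes(j-1)}\boxtimes R\to X^{\boxtimes(j-1)}$ as follows: include $R$ in $X\boxtimes Y$, apply $g$, and then apply $\tilde e$. Nesting $j$ inclusions by means of the braiding, and $j$ copies of $\tilde e$, gives a trace $t(g):R^{\boxtimes j}\to V$.

By naturality, the partial trace of the braiding of $X\boxtimes X$ or of its inverse factors through a multiple of $1\boxtimes e$ on $R\boxtimes X$. So it is zero. Hence $t$ vanishes on $B_{j-1}\sigma_{j-1}^{\pm1}B_{j-1}$, where $B_j$ is the braid group.

Define $j!$ braids recursively as $g'\sigma_{j-1}\cdots\sigma_i$, where $1\leq i\leq j$ and $g'$ is one of the chosen braids in $B_{j-1}$. If two of them, $g_1$ and $g_2$, have different indices $i$, then the braid relations give $g_1g_2^{-1}\in B_{j-1}\sigma_{j-1}^{\pm1}B_{j-1}$. By induction,
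\[
t(g_1g_2^{-1})=\delta_{g_1,g_2}(\tilde e|_R)^{\boxtimes j},
\]
and $(\tilde e|_R)^{\boxtimes j}$ is surjective. So the $j!$ braids, followed by the nested $\tilde e$, are linearly independent in $\Hom(X^{\boxtimes j}\boxtimes Y^{\boxtimes j},V)$. This contradicts Lemma \ref{lem:growth} for $M=Z$.

\smallskip
\noindent{\bf Step 2:} The coevaluation.

The module $Z$ is admissible, so the injection $Z/R\to Z^\vee$ dualizes to a surjection $Z\to(Z/R)^\vee$. By Step 1, $\tilde e$ defines an embedding $V\to(Z/R)^\vee$. Let $\iota:I\to Z$ be its preimage, with surjection $\varepsilon:I\to V$. Then $b=\tilde e\boxtimes\varepsilon$ on $Z\boxtimes I$. Proposition \ref{prop:dual} gives the first of the identities
\[
(e\boxtimes1)(1_Y\boxtimes\iota)=1_Y\boxtimes\varepsilon,\qquad(1\boxtimes e)(\iota\boxtimes1_X)=\varepsilon\boxtimes1_X.
\]
The second follows from the first after pairing with $Y$ through $e$.

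Computing $1\boxtimes e\boxtimes1$ on $I\boxtimes I$ in both ways gives $\iota\boxtimes\varepsilon=\varepsilon\boxtimes\iota$. Restricting to $I\boxtimes\ker\varepsilon$ shows that $\ker\varepsilon=0$. So $\iota\varepsilon^{-1}$ is a coevaluation.
\end{proof}

\begin{theorem}\label{thm:ribbon}
If $(V,K)$ is multiplicity-free and $V$ is simple and self-contragredient, then the Harish-Chandra modules of finite length form a ribbon category.
\end{theorem}
\begin{proof}
Let $Z$ be a tensor product of two simple modules. It is rigid, and $Z^\vee$ is the tensor product of their duals. Hence $Z\boxtimes Z^\vee$ is finitely generated, and so it is admissible. In particular $V$ has finite multiplicity in it.

Suppose that $Z$ has a filtration with $n$ non-zero layers. Choose a simple subquotient $M_i$ of each layer. The functors $Z\boxtimes-$ and $-\boxtimes M_i^\vee$ are exact. So the modules $M_i\boxtimes M_i^\vee$ occur in distinct layers of a filtration of $Z\boxtimes Z^\vee$. Each of them maps onto $V$. Thus $n$ is bounded, and $Z$ has finite length.

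By right exactness, the modules of finite length are closed under $\boxtimes$. By Proposition \ref{prop:dual} they form a locally finite abelian r-category. Such a category is rigid if its simple objects are \cite{CMSY}. The twist is compatible with duals because $L_0$ is self-adjoint for invariant pairings.
\end{proof}

\section{Affine vertex operator algebras}\label{sec:ex}

At a non-critical level, $V=L_k(\g)$ is simple, self-contragredient and of CFT type. We identify $\g^*$ with $\g$.

\begin{proof}[Proof of Corollary \ref{cor:affine}]
(1) The variety $X_V$ lies in the nilpotent cone \cite{A2}. For these pairs, $S(\g)^K$ is generated by $S(\g)^\g$ and $S(\fk)^K$ \cite{K}. So $(V,K)$ is multiplicity-free.

(2) Let $\theta$ be the involution, $x\in X_V$ and $y=\theta x\in X_V$. Assume that $2\mu(x)=x+y$ is nilpotent. We claim that $x$ and $y$ generate a Lie algebra of nilpotent elements.

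In the admissible cases, $X_V$ consists of elements of square zero in the smallest non-trivial representation \cite{A2}. There $(xy)^mx=(x+y)^{2m}x$ vanishes for large $m$, so all long words in $x,y$ vanish. In the remaining cases $X_V$ is the closure of the minimal nilpotent orbit \cite{AM}. By the Bruhat decomposition, two of its elements either lie in the nilradical of a Borel subalgebra, or are opposite root vectors. The second case is excluded because the sum would be semisimple and non-zero.

The Lie algebra generated by $x$ and $y$ is $\theta$-stable. By the Borel--Tits theorem it lies in the nilradical of a $\theta$-stable parabolic subalgebra. Such a subalgebra is defined by a cocharacter of $K$, and this cocharacter contracts $x$ to zero.
\end{proof}

Finally let $\g=\mathfrak{sl}_2$, let $k$ be admissible and let $K$ be a maximal torus. The weight modules of \cite{C} are Harish-Chandra modules, and they have finite length \cite{ACK}. Conversely, here $D=0$, so by Corollary \ref{cor:admissible} every $h_0$-eigenspace of a finitely generated Harish-Chandra module is restricted. The ribbon category of Theorem \ref{thm:ribbon} is therefore exactly $L_k(\mathfrak{sl}_2)\text{-wtmod}$.

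\end{document}
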